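\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\Sp{\mathbb S^2}
\def\F{\mathcal F}
\def\Q{\mathcal Q}
\def\LL{\mathcal L}
\def\q{\mathfrak q}
\def\d{\,{\rm d}}
\newcommand{\IP}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Problem}{Problem}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

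\title{\textbf{\textsc{Two-Dimensional Euler Equations with Weak Transport Noise: Global Inviscid Damping and Mixing of Vorticity}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Euler equations on the two-dimensional sphere with a smooth, isotropic transport noise of Stratonovich type. There is no friction, and the vorticity is only rearranged by the flow. We prove that, unless the noise consists of rigid rotations, the velocity of every solution with bounded vorticity tends to zero at an algebraic rate, in mean square and almost surely. The data may be arbitrarily large, the noise may be arbitrarily weak, and five Brownian motions suffice.

It follows that the vorticity mixes and that every nonzero solution has unbounded growth in all Sobolev norms of positive order. The decay is uniform with respect to viscosity, and it is exponential when the noise is strong compared with the vorticity. On the torus we obtain algebraic decay for a class of noises of arbitrarily high finite smoothness.

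The proof starts from the cancellation between the It\^o correction and the quadratic variation. In the energy norm we compute the remainder of this cancellation exactly and find that it has a sign. The remainder may involve only three modes. A change of measure, combined with a bound for the Euler nonlinearity in $H^{-3/2}$, converts it into decay of the whole energy.
\end{abstract}

\noindent\textbf{2020 AMS subject classification:} Primary: 60H15, 35Q31; Secondary: 76F25, 37A25.

\noindent\textbf{Keywords:} Euler equations; Transport noise; Cancellation properties; Inviscid damping; Mixing; Enhanced dissipation.

\tableofcontents

\section{Introduction: The Problem and the Main Results}\label{S:intro}

This paper concerns the long-time behavior of an ideal fluid on the unit sphere $\Sp\subset\R^3$ that is stirred by a smooth random velocity field. We write $\nabla$ and $\Delta$ for the gradient and the Laplacian on $\Sp$, and $\nabla^\perp\triangleq x\times\nabla$.

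Without noise, the vorticity $\omega$ has zero mean and solves
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Bounded vorticities give unique global solutions \cite{Yudovich}. These conserve the energy $\norm{u}_{L^2}^2$ and the distribution function of $\omega$.

We now add a random field, white in time, to the transporting velocity. Let $\{W_i\}$ be independent standard Brownian motions on a filtered probability space $(\Omega,\F,\{\F_t\},\mathbb P)$ satisfying the usual conditions, and let $\{\sigma_i\}$ be smooth divergence-free vector fields. Our model is
\begin{equation}\label{SEuler}
\left\{\begin{aligned}
&{\rm d}\omega+u\cdot\nabla\omega\d t=\nu\Delta\omega\d t+\varepsilon\sum_i\Q_i\omega\circ{\rm d}W_i,\qquad \Q_i\triangleq\sigma_i\cdot\nabla,\\
&u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega(0)=\omega_0\in L^\infty .
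\end{aligned}\right.
\end{equation}
Here $\varepsilon>0$ is the amplitude of the noise. The main case is $\nu=0$, which is the stochastic Euler equation of \cite{BFM,Holm}. We allow $\nu\ge0$ because the estimates are uniform in $\nu$.

The results are as follows. The method and the earlier literature are discussed in Section \ref{S:ideas}.

\smallskip
$\bullet$ For every smooth isotropic noise, the energy of \eqref{SEuler} is a supermartingale with an explicit dissipation rate (Theorem \ref{Thm-cancel} and identity \eqref{energy}).

$\bullet$ If the noise does not consist of rigid rotations, then for every $\varepsilon>0$ and every bounded $\omega_0$,
\[
\E\norm{u(t)}_{L^2}^2\le C(1+t)^{-\gamma},\qquad \gamma=\frac{c\,\varepsilon^2}{\varepsilon^2+\norm{\omega_0}_{L^\infty}},
\]
uniformly in $\nu\ge0$. The decay is exponential if $\norm{\omega_0}_{L^\infty}\le c\varepsilon^2$ (Theorem \ref{Thm-main}).

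$\bullet$ For $\nu=0$, the vorticity and all bounded passive tracers mix, small scales are created almost surely, and the state of rest carries the only invariant measure. For $\nu>0$, the enstrophy is dissipated in a time $O(\nu^{-1/(1+\gamma)})$ (Corollary \ref{Cor-main}).

$\bullet$ On $\T^2$ there are noises of any prescribed finite smoothness for which the energy decays algebraically, again for all amplitudes and all bounded data (Theorem \ref{Thm-torus}).

\subsection{Isotropic Transport Noise}

A divergence-free field on $\Sp$ has a stream function. If the field is centered and Gaussian and its law is invariant under rotations, then the covariance of the stream function is scalar on each space of spherical harmonics. Let $\{Y_{n,m}\}_{|m|\le n}$ be a real orthonormal basis of the harmonics of degree $n$. The general smooth isotropic noise is therefore
\begin{equation}\label{noise}
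\sigma_i=a_n\nabla^\perp Y_{n,m},\quad i=(n,m),\quad n\ge1,\qquad a_n\ge0,\quad \sup_n n^ka_n<\infty\ \text{ for all }k .
\end{equation}
The fields with $n=1$ generate rigid rotations, which conserve the energy. We exclude only the case in which these are the sole fields present.

\begin{Assumption}\label{Hypo}
The noise has the form \eqref{noise}, and $a_{n_0}>0$ for some $n_0\ge2$.
\end{Assumption}

\subsection{The Mixing Problem for the Euler Equations}

Two conjectures guide the long-time theory of \eqref{Euler}. According to \v{S}ver\'ak, a generic vorticity orbit is not precompact in $L^2$. According to Yudovich, a generic solution has unbounded vorticity gradient. We refer to \cite{DE} for both. Inviscid damping, that is, strong convergence of the velocity caused by weak convergence of the vorticity, has been proved for very smooth perturbations of particular steady states \cite{BM,IJ}.

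For a \emph{passive} scalar, smooth nondegenerate transport noise of any amplitude causes mixing \cite{DKK,GY,CDG,LTZ}. The vorticity, however, acts back on the velocity and can form stable vortices that resist a weak strain. The results on mixing by smooth noise in the nonlinear case that we know of either send the noise to high frequencies \cite{FGL1,FGL2} or regularize the equation \cite{LTZ}. They leave the following question open.

\begin{Problem}\label{Problem}
Fix a spatially smooth transport noise and let $\nu=0$. Does the vorticity of every bounded solution of \eqref{SEuler} converge weakly to zero as $t\to\infty$? Can this happen when the noise is arbitrarily weak?
\end{Problem}

We settle Problem \ref{Problem} for all smooth isotropic noises on $\Sp$. The answer is positive, for every $\varepsilon>0$, exactly when Assumption \ref{Hypo} holds. Thus the conclusions of the two conjectures hold for the stochastic equation almost surely, from every nonzero datum. We make no claim about the deterministic conjectures.

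\subsection{Plan of the Paper}

Section \ref{S:ideas} explains the method and its sources, and Section \ref{S:notation} fixes the notation. The cancellation identity is proved in Section \ref{S:cancel} and applied to \eqref{SEuler} in Section \ref{S:Euler}. Section \ref{S:extensions} treats the torus and lists what remains open. Appendix \ref{S:appendix} contains the nonlinear estimates, It\^o's formula and the well-posedness of \eqref{SEuler}.

\section{Difficulties, Main Ideas, and Earlier Work}\label{S:ideas}

$\bullet$ \textbf{\textit{A cancellation with a sign.}} It\^o's formula for a Sobolev norm produces the combination
\begin{equation}\label{KTW}
\IP{\Q^2f,f}_{H^s}+\IP{\Q f,\Q f}_{H^s}.
\end{equation}
Each term loses derivatives, but the sum is bounded by $C\norm{f}_{H^s}^2$. This is the central estimate of Karlsen, Tang and Wang \cite{KTW}, who prove it uniformly over bounded families of nearly skew-adjoint pseudo-differential operators. Earlier versions are in \cite{CFH,Tang}. In \cite{KTW} the remainder is an error term, and decay comes from friction and from an additional nonlinear It\^o noise.

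We use the remainder itself as the source of decay. For $s=-1$ the Euler nonlinearity does not contribute to the norm. We show that for this value of $s$, after summation over an isotropic family, \eqref{KTW} cancels to all orders and leaves a \emph{nonpositive} smoothing form. No comparison between the noise and the nonlinearity is needed to obtain a Lyapunov function.

Several earlier computations point in this direction. Kraichnan \cite{Kraichnan} noticed that uniform straining does not change the energy of an isotropic field of small eddies. Coti Zelati, Drivas and Gvalani \cite{CDG} found an exact decay law for the $\dot H^{-s}$ norms, $0<s<d/2$, of a passive scalar in a self-similar flow. The energy is the endpoint $s=d/2=1$ of that range. For \emph{rough} Kraichnan noise, Coghi and Maurelli \cite{CM} showed that the energy balance of the Euler equations contains a coercive term; see also \cite{GGM,LT}. That coercivity comes from the lack of Lipschitz regularity of the noise and is absent here.

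\smallskip
$\bullet$ \textbf{\textit{Degenerate dissipation.}} If the noise has degree at most $n$, the energy dissipation involves only harmonics of degree less than $n$. We must show that energy returns to these few modes. Under the noise alone, the mean spectrum evolves by a Markov jump process on the degrees, as it does on the torus in \cite{LTZ}. The energy weight is harmonic for this process away from the lowest modes. Convexity then shows that the noise \emph{increases} $\norm{\omega}_{H^{-3/2}}^2$ at an exponential rate, up to an error controlled by the dissipation. Since this norm is bounded, the growth forces energy to be dissipated.

\smallskip
$\bullet$ \textbf{\textit{Weak noise.}} We prove that
\[
\norm{u\cdot\nabla\omega}_{H^{-3/2}}\le C\norm{\omega}_{L^\infty}\norm{\omega}_{H^{-3/2}},
\]
with no logarithmic loss. Even so, for small $\varepsilon$ the nonlinearity is much faster than the noise and can cancel its mean effect. We therefore pass to a high moment of the $H^{-3/2}$ norm, which is sensitive to rare bursts of the noise. A burst is produced by adding a large drift to one Brownian motion for a short time. H\"older's inequality makes the cost of this drift negligible in a sufficiently high moment. The combination of Girsanov's theorem with H\"older's inequality is borrowed from the proofs of Harnack inequalities with power \cite{Wang}.

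\smallskip
$\bullet$ \textbf{\textit{Comparison with known results.}} Flandoli, Galeati and Luo \cite{FGL1,FGL2} show that, on a fixed time interval, the stochastic Euler equations approach the deterministic Navier--Stokes equations as the noise moves to high frequencies. The energy can thus be made small, with a noise that depends on the accuracy required. Luo, Tang and Zhao \cite{LTZ}, whose work is closest to ours, prove mixing for a regularized Euler equation. Enhanced dissipation for the Navier--Stokes equations is obtained in \cite{Luo} by a suitable choice of strong noise. The recent ergodic results for inviscid fluids in \cite{KTW,BFZ} rely on friction. In Theorem \ref{Thm-main} the noise is fixed in advance, may have finite rank and may be arbitrarily weak. The nonlinearity is unchanged and there is no friction.

\section{Notation and Preliminaries}\label{S:notation}

\subsection{Function Spaces and Spherical Harmonics}

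The inner product and the norm of $L^2(\Sp)$ are $\IP{\cdot,\cdot}$ and $\norm{\cdot}$. Let $\Pi_l$ be the projection onto the space $\mathcal H_l$ of harmonics of degree $l$, and let $P_l$ be the Legendre polynomial. We set
\[
\lambda_l\triangleq l(l+1)=2P_l'(1),\qquad \kappa_l\triangleq\frac{2l+1}{4\pi},\qquad \Lambda\triangleq(-\Delta)^{1/2}.
\]
Negative powers of $\Lambda$ are taken to vanish on constants. For $f$ with zero mean,
\[
\norm{f}_s^2\triangleq\sum_{l\ge1}\lambda_l^s\norm{\Pi_lf}^2 .
\]
In particular $\norm{u}=\norm{\omega}_{-1}$. We use the addition theorem and the Funk--Hecke formula \cite{DX}:
\begin{gather}
\sum_mY_{n,m}(x)Y_{n,m}(y)=\kappa_nP_n(x\cdot y),\label{addition}\\
\iint k(x\cdot y)f(x)f(y)\d x\d y=2\pi\sum_{l\ge0}\norm{\Pi_lf}^2\int_{-1}^1kP_l\d z.\label{FH}
\end{gather}
On functions with zero mean, $\Lambda^{-2}$ has the kernel $-\frac1{4\pi}\log(1-x\cdot y)$.

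Constants $c,C$, with or without numerical subscripts, depend only on the sequence $(a_n)$ unless we say otherwise. We write $A\lesssim B$ for $A\le CB$.

\subsection{Quadratic Forms and the Basic Cancellation Estimate}

For a symmetric operator $A$ let $\q_A(f)\triangleq\IP{Af,f}$. Since $\Q_i$ is skew-symmetric, the commutator $[A,\Q_i]$ is symmetric. We define
\[
X_i\q_A\triangleq\q_{[A,\Q_i]},\qquad \LL\triangleq\frac12\sum_iX_i^2 .
\]
For smooth $f$,
\begin{equation}\label{X}
X_i\q_A(f)=2\IP{Af,\Q_if},\qquad \tfrac12X_i^2\q_A(f)=\IP{Af,\Q_i^2f}+\IP{A\Q_if,\Q_if}.
\end{equation}
For $A=\Lambda^{2s}$ the last expression is \eqref{KTW}. We abbreviate $N_s(f)\triangleq\norm{f}_{-s}^2$. The following lemma is the form of \cite[Theorem 4.1]{KTW} that we need.

\begin{Lemma}\label{Lem-cancel}
Let $A$ be a symmetric scalar pseudo-differential operator of order $-2s$ on $\Sp$, with $s\ge0$. Then so is $[A,\Q_i]$, and
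\[
\sum_i\big(|X_i\q_A(f)|+|X_i^2\q_A(f)|\big)\le C_A\norm{f}_{-s}^2
\]
for all $f\in L^2$ with zero mean. The constant is uniform over bounded families of such operators.
\end{Lemma}

\begin{proof}
The commutator of scalar operators of orders $-2s$ and $1$ has order $-2s$, and it depends continuously on both symbols \cite{Taylor}. Hence the norms of $[A,\Q_i]$ and $[[A,\Q_i],\Q_i]$ from $H^{-s}$ to $H^s$ are at most $C_A\norm{\sigma_i}_{C^k}$ and $C_A\norm{\sigma_i}^2_{C^k}$, for some $k$. These bounds are summable, because $\norm{Y_{n,m}}_{C^{k+1}}$ grows polynomially in $n$.
\end{proof}

The lemma applies to $\Lambda^{-2s}$. It also applies to the family $\{e^{\tau\Delta}\}_{0<\tau\le1}$, which is bounded in order zero \cite[Chapter XII]{Taylor}.

\section{Signed Cancellation Properties of Isotropic Transport Noise}\label{S:cancel}

\subsection{Statement and an Example}

Define the nonnegative form
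\begin{equation}\label{D}
D(f)\triangleq\frac12\sum_{n\ge2}a_n^2\kappa_n\sum_{1\le l<n}(\lambda_n-\lambda_l)\norm{\Pi_lf}^2 .
\end{equation}
By the rapid decay of $(a_n)$, we have $D\lesssim N_1$.

\begin{Theorem}[\textbf{Signed cancellation}]\label{Thm-cancel}
Let Assumption \ref{Hypo} hold. There is $c_0>0$ such that, for all $f\in L^2$ with zero mean,
\begin{align}
\LL N_1(f)&=-D(f),\label{cancel-1}\\
\LL N_{1/2}(f)&\le-c_0N_{1/2}(f),\label{cancel-2}\\
\max_{|m|\le n_0}X_{(n_0,m)}^2N_{3/2}(f)&\ge c_0N_{3/2}(f)-D(f).\label{cancel-3}
\end{align}
\end{Theorem}

\begin{Example}
Let $a_2=1$ and $a_n=0$ otherwise. The noise is driven by five Brownian motions, and its stream functions are the harmonic quadratic polynomials. Here $D(f)=\frac5{2\pi}\norm{\Pi_1f}^2$, so the dissipation depends only on the angular momentum of the fluid.
\end{Example}

\subsection{Proof of Theorem \ref{Thm-cancel}}

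By Lemma \ref{Lem-cancel} we may assume that $f$ is a polynomial. We have $\LL=\sum_na_n^2\LL_n$, where $\LL_n$ is built from the fields $v_m\triangleq\nabla^\perp Y_{n,m}$, $|m|\le n$. In the first three steps $n$ is fixed.

\paragraph{Step 1: The two-point operator.}
Let $Z_m\triangleq v_m(x)\cdot\nabla_x+v_m(y)\cdot\nabla_y$, a divergence-free field on $\Sp\times\Sp$. If a form $\q$ has a smooth kernel $k(z)$, where $z=x\cdot y$, then \eqref{X} and two integrations by parts show that $\LL_n\q$ has the kernel $\frac12\sum_mZ_m^2k$. We claim that
\begin{equation}\label{two-point}
\sum_mZ_m^2k=(b_nk')',\qquad b_n(z)\triangleq2\kappa_n(1-z^2)\big(P_n'(1)-P_n'(z)\big).
\end{equation}
This is the generator of the distance in an isotropic flow, a classical object \cite{Raimond}. We include the computation.

Put $\xi\triangleq x\times y$. This vector is tangent to $\Sp$ at both $x$ and $y$, and $|\xi|^2=1-z^2$. We have
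\[
Z_mz=v_m(x)\cdot y+v_m(y)\cdot x=\xi\cdot\nabla Y_{n,m}(y)-\xi\cdot\nabla Y_{n,m}(x).
\]
For $x',y'\in\{x,y\}$, differentiating \eqref{addition} in the fixed direction $\xi$ in each variable gives
\[
\sum_m\big(\xi\cdot\nabla Y_{n,m}(x')\big)\big(\xi\cdot\nabla Y_{n,m}(y')\big)=\kappa_n|\xi|^2P_n'(x'\cdot y').
\]
Hence $\sum_m(Z_mz)^2=b_n(z)$. By rotation invariance, $\sum_mZ_m^2k$ is a function of $z$. Under the product measure, $z$ is uniformly distributed on $[-1,1]$. Integration by parts on $\Sp\times\Sp$ therefore yields
\[
\int_{-1}^1j\sum_mZ_m^2k\d z=-\int_{-1}^1b_nk'j'\d z
\]
for all smooth $j(z)$. This proves \eqref{two-point}.

\paragraph{Step 2: The energy.}
Apply \eqref{two-point} to $k_\eta(z)=-\frac1{4\pi}\log(1+\eta-z)$ and let $\eta\downarrow0$. These kernels converge in $L^1$. Since $b_n$ is a polynomial vanishing to second order at $z=1$, the functions $(b_nk_\eta')'$ are uniformly bounded. For $z<1$ they converge to
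\[
\frac{\kappa_n}{2\pi}\Big(P_n'(1)-\big((1+z)P_n'\big)'\Big).
\]
The constant does not contribute when $f$ has zero mean. The polynomial $((1+z)P_n')'$ has degree $n-1$, so it is orthogonal to $P_l$ for $l\ge n$. For $l<n$, two integrations by parts give
\[
\int_{-1}^1\big((1+z)P_n'\big)'P_l\d z=2P_n'(1)-2P_l'(1)+\int_{-1}^1P_n\big((1+z)P_l'\big)'\d z=\lambda_n-\lambda_l .
\]
By \eqref{FH},
\begin{equation}\label{shell}
\LL_nN_1(f)=-\frac{\kappa_n}2\sum_{l\ge1}(\lambda_n-\lambda_l)_+\norm{\Pi_lf}^2 .
\end{equation}
Summation over $n$ gives \eqref{cancel-1}.

\paragraph{Step 3: The jump rates.}
The spaces $\mathcal H_l$ are irreducible and pairwise inequivalent representations of $SO(3)$. Every invariant quadratic form on polynomials is therefore of the type
\[
\q[w](f)\triangleq\sum_lw(l)\norm{\Pi_lf}^2 .
\]
In particular, there are numbers $\Gamma_n(l,j)\ge0$ such that
\[
\sum_m\norm{\Pi_j(v_m\cdot\nabla f)}^2=\Gamma_n(l,j)\norm{f}^2,\qquad f\in\mathcal H_l .
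\]
They vanish if $l=0$ or $j=0$. Taking Hilbert--Schmidt norms and using skew-symmetry, we get $\kappa_l\Gamma_n(l,j)=\kappa_j\Gamma_n(j,l)$. The form $\LL_n\q[w]$ is invariant, and evaluating \eqref{X} on $\mathcal H_l$ gives
\begin{equation}\label{chain}
\LL_n\q[w]=\q[L_nw],\qquad L_nw(l)\triangleq\sum_j\Gamma_n(l,j)\big(w(j)-w(l)\big).
\end{equation}
The form $\q[w]$ has the kernel $\sum_lw(l)\kappa_lP_l$. We take $w=\kappa_l^{-1}\mathbf 1_{\{l\}}$ and compare \eqref{chain} with \eqref{two-point}:
\begin{equation}\label{Legendre}
\tfrac12(b_nP_l')'=\sum_j\Gamma_n(l,j)(P_j-P_l).
\end{equation}
The left side has degree at most $l+n-1$. By the symmetry of the rates, $\Gamma_n(l,j)=0$ for $|l-j|\ge n$.

For $l,j\ge1$ put $x_{lj}\triangleq\lambda_l/\lambda_j$. Differentiating \eqref{Legendre} at $z=1$, where $b_n=b_n'=0$ and $b_n''=8\kappa_nP_n''(1)$, gives the first of the following identities. The second restates \eqref{shell}:
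\begin{equation}\label{moments}
\sum_j\Gamma_n(l,j)(x_{lj}^{-1}-1)=4\kappa_nP_n''(1),\qquad
\sum_j\Gamma_n(l,j)(x_{lj}-1)=-\frac{\kappa_n}2\lambda_l(\lambda_n-\lambda_l)_+ .
\end{equation}
For $n\ge2$ we deduce that
\begin{equation}\label{variance}
\inf_{l\ge1}\sum_j\Gamma_n(l,j)\big(x_{lj}+x_{lj}^{-1}-2\big)>0 .
\end{equation}
Indeed, for $l\ge n$ the sum equals $4\kappa_nP_n''(1)>0$. For each of the finitely many $l<n$, the first identity in \eqref{moments} shows that $\Gamma_n(l,j)>0$ for some $j\ne l$.

\paragraph{Step 4: Convexity.}
Let $\varphi_s(x)\triangleq x^s-1-s(x-1)$. By \eqref{chain} and \eqref{moments},
\[
(L_n\lambda^{-s})(l)=-\frac{s\kappa_n}2\lambda_l^{1-s}(\lambda_n-\lambda_l)_++\lambda_l^{-s}\sum_j\Gamma_n(l,j)\varphi_s(x_{lj}).
\]
We have $\varphi_{1/2}\le0\le\varphi_{3/2}$. For $n=n_0$, the ratios $x_{lj}$ that occur lie in a compact subset of $(0,\infty)$. On that set, $|\varphi_s(x)|\ge c(x+x^{-1}-2)$ for $s=\frac12$ and $s=\frac32$.

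For $s=\frac12$, it follows that $L_n\lambda^{-1/2}\le0$ for all $n$. By \eqref{variance}, also $L_{n_0}\lambda^{-1/2}\le-c\lambda^{-1/2}$. This proves \eqref{cancel-2}. For $s=\frac32$, we obtain
\[
\frac12\sum_{|m|\le n_0}X_{(n_0,m)}^2N_{3/2}=a_{n_0}^2\LL_{n_0}N_{3/2}\ge cN_{3/2}-\frac32D .
\]
The maximum of the $2n_0+1\ge5$ terms is at least their average, and \eqref{cancel-3} follows.\qed

\section{The Stochastic Euler Equations on the Sphere}\label{S:Euler}

\subsection{Solutions and Tracers}

All initial data are deterministic, bounded and of zero mean. We read $u\cdot\nabla\omega$ as ${\rm div}(u\omega)$.

\begin{Definition}\label{Def}
A \textbf{solution} of \eqref{SEuler} is an adapted process $\omega$, weakly continuous in $L^2$, with the following properties almost surely. First, $\norm{\omega(t)}_{L^\infty}\le\norm{\omega_0}_{L^\infty}$ for all $t$. Second, $\omega\in L^2_{\rm loc}([0,\infty);H^1)$ if $\nu>0$. Third, the identity
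\begin{equation}\label{Ito-form}
\omega(t)=\omega_0+\int_0^t\Big(\nu\Delta\omega-u\cdot\nabla\omega+\frac{\varepsilon^2}2\sum_i\Q_i^2\omega\Big)\d t'+\varepsilon\sum_i\int_0^t\Q_i\omega\d W_i
\end{equation}
holds in $H^{-2}$. A \textbf{tracer} is a process $\theta$ with the same properties, with $(\theta,\theta_0)$ in place of $(\omega,\omega_0)$, while $u$ remains the velocity of $\omega$.
\end{Definition}

For every $\omega_0$ and every $\nu\ge0$ there is a unique solution (Proposition \ref{Prop-wp}).

\subsection{Global Inviscid Damping and Its Consequences}

\begin{Theorem}[\textbf{Decay of the energy}]\label{Thm-main}
Let Assumption \ref{Hypo} hold. There is $c>0$, depending only on $(a_n)$, with the following property. Let $\varepsilon,M>0$ and $\nu\ge0$, and let $\omega$ solve \eqref{SEuler} with $\norm{\omega_0}_{L^\infty}\le M$.
\begin{enumerate}[label={\bf(\arabic*)},leftmargin=0.8cm]
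\item $($\textbf{Arbitrary amplitude}$)$ With $\gamma\triangleq c\varepsilon^2/(\varepsilon^2+M)$,
\begin{equation}\label{decay}
\E\norm{u(t)}^2\le C_{\varepsilon,M}(1+t)^{-\gamma},\qquad t\ge0 .
\end{equation}
The constant $C_{\varepsilon,M}$ does not depend on $\nu$ or $\omega_0$.
\item $($\textbf{Large amplitude}$)$ If $M\le c\varepsilon^2$, then
\[
\E\norm{u(t)}^2\le\E\norm{\omega(t)}_{-1/2}^2\le e^{-c\varepsilon^2t}\norm{\omega_0}_{-1/2}^2,\qquad t\ge0 .
\]
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{Cor-main}
In the setting of Theorem \ref{Thm-main}\,{\rm(1)}, the following statements hold.
\begin{enumerate}[label={\bf(\arabic*)},leftmargin=0.8cm]
\item $($\textbf{Almost sure damping}$)$ Almost surely, $\norm{u(t)}=O(t^{-\gamma/4})$ and $\omega(t)\rightharpoonup0$ in $L^2$. The Dirac mass at $0$ is the only invariant probability measure carried by bounded vorticities.
\item $($\textbf{Creation of small scales}$)$ Let $\nu=0$ and $\omega_0\ne0$. Almost surely, no sequence $\omega(t_k)$ with $t_k\to\infty$ converges in $L^2$, and
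\[
\liminf_{t\to\infty}\,t^{-s\gamma/4}\norm{\omega(t)}_s>0\qquad\text{for every }s>0 .
\]
\item $($\textbf{Mixing of tracers}$)$ Every tracer satisfies $\E\norm{\theta(t)}_{-1/2}^2\le C_{\varepsilon,M}\norm{\theta_0}_{L^\infty}^2(1+t)^{-\gamma/2}$.
\item $($\textbf{Enhanced dissipation}$)$ If $\nu>0$, then $\E\norm{\omega(t)}^2\le C_{\varepsilon,M}\,\nu^{-1}t^{-1-\gamma}$ for $t>0$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
Let $\nu=0$. Identities \eqref{shell} and \eqref{energy} hold for every noise of the form \eqref{noise}. If Assumption \ref{Hypo} fails, then $D=0$ and the mean energy is constant, so the assumption is necessary. Moreover, $D\lesssim N_1$ gives $\E\norm{u(t)}^2\ge e^{-C\varepsilon^2t}\norm{u(0)}^2$. The exponential rate in Theorem \ref{Thm-main}\,(2) thus has the optimal order.
\end{Remark}

\subsection{Proof of Theorem \ref{Thm-main}}

The process $\varepsilon^{-2}\omega(\varepsilon^{-2}t)$ solves \eqref{SEuler} with rescaled Brownian motions and with $(\varepsilon,M,\nu)$ replaced by $(1,M/\varepsilon^2,\nu/\varepsilon^2)$. We therefore assume from now on that $\varepsilon=1$. Constants that may depend on $M$ are written $C_M$.

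We use two deterministic estimates, proved in Lemma \ref{Lem-nonlinear}:
\begin{align}
\norm{u\cdot\nabla\omega}_{-3/2}&\lesssim\norm{\omega}_{L^\infty}\norm{\omega}_{-3/2},\label{NL1}\\
|\IP{u\cdot\nabla\theta,\Lambda^{-1}\theta}|&\lesssim\norm{\theta}_{L^\infty}\norm{\omega}_{-1/2}\norm{\theta}_{-1/2}.\label{NL2}
\end{align}

\paragraph{Step 1: The energy balance.}
Set
\[
\mathscr D(t)\triangleq D(\omega(t))+2\nu\norm{\omega(t)}^2,\qquad y(t)\triangleq\E\norm{u(t)}^2 .
\]
Since $u\cdot\nabla\Lambda^{-2}\omega=0$, It\^o's formula (Lemma \ref{Lem-Ito}) and \eqref{cancel-1} give
\begin{equation}\label{energy}
{\rm d}\norm{u}^2=-\mathscr D\d t+\sum_iX_iN_1(\omega)\d W_i .
\end{equation}
Thus $\norm{u}^2$ is a bounded supermartingale, $y$ is continuous and nonincreasing, and
\begin{equation}\label{budget}
\int_T^\infty\E\mathscr D(t)\d t\le y(T),\qquad T\ge0 .
\end{equation}
The enstrophy balance \eqref{enstrophy} and Poincar\'e's inequality bound $2\nu\int_0^\infty\norm{\omega}^2\d t$ by $\norm{\omega_0}^2$. Hence, uniformly in $\nu$ and $t$,
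\begin{equation}\label{bounded}
D(\omega(t))+\int_t^{t+1}\mathscr D\d t'\le C_M\quad\text{a.s.}
\end{equation}

\paragraph{Step 2: Growth of a high moment.}
Write $N(t)\triangleq N_{3/2}(\omega(t))$ and $\E_t\triangleq\E[\,\cdot\,|\F_t]$.

\begin{Lemma}\label{Lem-growth}
There are $\beta>1$, $h\in(0,1]$ and $p\in(1,C(1+M)]$, depending only on $(a_n)$ and $M$, such that for every $t\ge0$,
\begin{equation}\label{growth}
\beta^pN(t)^p\le\E_tN(t+h)^p+C_M\Big(D(\omega(t))+\E_t\int_t^{t+h}\mathscr D\d t'\Big)\quad\text{a.s.}
\end{equation}
\end{Lemma}

\begin{proof}
Let $I\triangleq\{(n_0,m):|m|\le n_0\}$. For $i\in I$ and $0\le k\le3$, consider the forms $\q_{i,k}\triangleq X_i^kN_{3/2}$. There are finitely many of them, and each is given by an operator of order $-3$. For such an operator $A$, estimate \eqref{NL1} gives
\[
|\IP{A\omega,u\cdot\nabla\omega}|\lesssim MN,\qquad \nu|\IP{A\omega,\Delta\omega}|\lesssim\nu\norm{\omega}^2 .
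\]
By Lemmas \ref{Lem-cancel} and \ref{Lem-Ito}, we therefore have
\begin{equation}\label{forms}
\begin{gathered}
{\rm d}\q_{i,k}(\omega)=r_{i,k}\d t+\sum_jX_j\q_{i,k}(\omega)\d W_j,\\
|\q_{i,k}(\omega)|\le C_1N,\qquad |r_{i,k}|\le C_1\big((1+M)N+\mathscr D\big).
\end{gathered}
\end{equation}
The martingale parts have bounded integrands.

Fix $t$. By \eqref{cancel-3}, we can choose an $\F_t$-measurable index $i\in I$ and an $\F_t$-measurable sign $\varsigma\in\{-1,1\}$ such that
\begin{equation}\label{choice}
\varsigma\,\q_{i,1}(\omega(t))\ge0,\qquad \q_{i,2}(\omega(t))\ge c_0N(t)-D(\omega(t)).
\end{equation}
Let $\delta\in(0,1]$ and $h\in(0,(1+M)^{-1}]$, to be chosen below. Define
\[
\rho\triangleq\exp\Big(\frac{\varsigma\delta}h\big(W_i(t+h)-W_i(t)\big)-\frac{\delta^2}{2h}\Big),\qquad \widehat\E\,G\triangleq\E_t[\rho\, G].
\]
By Girsanov's theorem, under the measure $\rho\,\mathbb P$ the process $W_i$ acquires the drift $\varsigma\delta/h$ on $[t,t+h]$, while the other Brownian motions are unchanged. Put
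\[
g_k(r)\triangleq\varsigma^k\,\widehat\E\,\q_{i,k}(\omega(t+r)),\quad 0\le r\le h,\qquad \Theta\triangleq\widehat\E\int_t^{t+h}\mathscr D\d t' .
\]
Then \eqref{forms} gives $|g_k|\le C_1g_0$ for $k\le3$. For $k=0,1,2$, it also gives
\begin{equation}\label{hierarchy}
\Big|g_k(r)-g_k(0)-\frac\delta h\int_0^rg_{k+1}\d r'\Big|\le C_1\Big((1+M)\int_0^rg_0\d r'+\Theta\Big).
\end{equation}
Since $\delta+(1+M)h\le2$, the case $k=0$ and Gr\"onwall's inequality yield $g_0\lesssim N(t)+\Theta$ on $[0,h]$. Consequently $|g_3|\lesssim N(t)+\Theta$, and the right side of \eqref{hierarchy} is at most $C((1+M)hN(t)+\Theta)$. We now use \eqref{hierarchy} for $k=2$, $1$ and $0$ in turn, and obtain
\[
g_0(h)\ge N(t)+\delta g_1(0)+\frac{\delta^2}2g_2(0)-C_2\big(\delta^3+(1+M)h\big)N(t)-C_2\Theta .
\]
Choose
\[
\delta\triangleq\min\Big\{1,\frac{c_0}{8C_2}\Big\},\qquad h\triangleq\frac{\delta^3}{1+M},\qquad \beta^3\triangleq1+\frac{c_0\delta^2}4 .
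\]
In view of \eqref{choice}, we arrive at
\begin{equation}\label{tilted}
\beta^3N(t)\le\widehat\E N(t+h)+C\big(D(\omega(t))+\Theta\big).
\end{equation}

It remains to remove the density. For $p>1$ and $G\ge0$, H\"older's inequality gives
\[
\widehat\E\,G\le\exp\Big(\frac{\delta^2}{2h(p-1)}\Big)(\E_tG^p)^{1/p}.
\]
Take $p\triangleq1+\delta^2/(2h\log\beta)$. Then $p\lesssim1+M$, and the exponential equals $\beta$. Hence \eqref{tilted} implies
\[
\beta^2N(t)\le\big(\E_tN(t+h)^p\big)^{1/p}+CD(\omega(t))+C\Big(\E_t\Big(\int_t^{t+h}\mathscr D\d t'\Big)^p\Big)^{1/p}.
\]
Raise this to the power $p$ and use $(a+b)^p\le\beta^pa^p+C_Mb^p$ for $a,b\ge0$. By \eqref{bounded}, the $p$-th powers of the dissipation terms are at most $C_M$ times their first powers. This proves \eqref{growth}.
\end{proof}

\paragraph{Step 3: Algebraic decay.}
Take expectations in \eqref{growth} and integrate over $t\in[T,T']$. By \eqref{budget},
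\[
(\beta^p-1)\int_T^{T'}\E N(t)^p\d t\le\int_{T'}^{T'+h}\E N(t)^p\d t+C_My(T).
\]
For $t\ge T$ we have $\E N(t)^p\le C_My(t)\le C_My(T)$. Letting $T'\to\infty$ gives
\[
\int_T^\infty\E N(t)^p\d t\le C_My(T).
\]
By interpolation, $\norm{u}^3=\norm{\omega}_{-1}^3\le N\norm{\omega}\le C_MN$. With $q\triangleq3p/2$, Jensen's inequality then yields
\[
Y(T)\triangleq\int_T^\infty y(t)^q\d t\le C_My(T).
\]
In other words, $Y^q\le-C_MY'$, and so $Y(T)\le C_MT^{-1/(q-1)}$. Since $y$ is nonincreasing, $Ty(2T)^q\le Y(T)$. Therefore
\[
y(2T)\le C_MT^{-1/(q-1)}.
\]
As $y\le C_M$ and $1/(q-1)\ge c/(1+M)$, this proves \eqref{decay}.

\paragraph{Step 4: Exponential decay.}
Let $\theta$ be a tracer. We apply Lemma \ref{Lem-Ito} with $A=\Lambda^{-1}$ and drop the viscous term, which is nonpositive. By \eqref{cancel-2} and \eqref{NL2},
\begin{equation}\label{tracer}
\frac{\rm d}{{\rm d}t}\E\norm{\theta}_{-1/2}^2\le-c_0\E\norm{\theta}_{-1/2}^2+C\norm{\theta_0}_{L^\infty}\E\big[\norm{\omega}_{-1/2}\norm{\theta}_{-1/2}\big].
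\end{equation}
For $\theta=\omega$ and $M\le c_0/(2C)$, this gives part (2).\qed

\subsection{Proof of Corollary \ref{Cor-main}}

We again take $\varepsilon=1$.

(1) The maximal inequality for the supermartingale $\norm{u}^2$ gives
\[
\mathbb P\Big(\sup_{t\ge2^k}\norm{u(t)}^2>2^{-k\gamma/2}\Big)\le C_M2^{-k\gamma/2}.
\]
The rate follows from the Borel--Cantelli lemma. Since $\omega$ is bounded in $L^2$ and tends to $0$ in $H^{-1}$, it tends to $0$ weakly. If $\mu$ is an invariant probability measure carried by $L^\infty$, then
\[
\int\min\{1,\norm{\omega_0}_{-1}\}\,\mu({\rm d}\omega_0)=\int\E\min\{1,\norm{\omega(t)}_{-1}\}\,\mu({\rm d}\omega_0).
\]
The right side tends to $0$ by dominated convergence, so $\mu$ is the Dirac mass at $0$.

(2) By \eqref{enstrophy}, $\norm{\omega(t)}=\norm{\omega_0}>0$. Together with (1), this excludes strong limit points. Interpolation gives $\norm{\omega_0}^{1+s}\le\norm{u(t)}^s\norm{\omega(t)}_s$, and the lower bound follows from (1).

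(3) We have $\E\norm{\omega}_{-1/2}^2\le\E[\norm{u}\norm{\omega}]\le C_M(1+t)^{-\gamma/2}$. Insert this into \eqref{tracer} and apply the inequalities of Young and Gr\"onwall.

(4) Let $e(t)\triangleq\E\norm{\omega(t)}^2$. The Cauchy--Schwarz inequality gives $e^2\le y\,\E\norm{\nabla\omega}^2$. By \eqref{enstrophy}, $(1/e)'\ge2\nu/y$ as long as $e>0$. Integrating and using \eqref{decay} proves the claim.\qed

\section{An Extension and Open Problems}\label{S:extensions}

\subsection{The Flat Torus}

The torus $\T^2=\R^2/\Z^2$ has no continuous group of rotations. The sign in \eqref{cancel-1} nevertheless persists for suitable noises with a radial covariance of short range. Write $\IP{\xi}\triangleq(1+|\xi|^2)^{1/2}$ and fix $\alpha>1$. Let $F$ be a radial function on $\R^2$ such that
\[
c\IP{\xi}^{-2\alpha-4}\le F(\xi)\le C\IP{\xi}^{-2\alpha-4},\qquad {\rm supp}\,\widehat F\subset\{|x|\le1\},
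\]
where the Fourier transform has the kernel $e^{-2\pi{\rm i}x\cdot\xi}$. For example, one may convolve $\IP{\xi}^{-2\alpha-4}$ with a nonzero, nonnegative radial Schwartz function whose Fourier transform is supported in the unit ball. In this subsection constants depend on $F$.

For $R\ge4$, let $\{\sigma_i\}$ consist of the fields
\begin{equation}\label{torus-noise}
F(j/R)^{1/2}\,\nabla^\perp\cos(2\pi j\cdot x),\qquad F(j/R)^{1/2}\,\nabla^\perp\sin(2\pi j\cdot x),
\end{equation}
with one $j$ taken from each pair $\pm j\in\Z^2\setminus\{0\}$. Then $\sum_i\norm{\sigma_i}_{C^r}^2<\infty$ for all $r<\alpha$. For $\nu=0$, solutions with bounded vorticity exist, are unique and are transported by an area-preserving flow \cite{BFM}.

\begin{Theorem}[\textbf{Decay on the torus}]\label{Thm-torus}
There is $R_0=R_0(F)$ such that the following holds for the noise \eqref{torus-noise} with $R\ge R_0$. For all $\varepsilon,M>0$ and $\nu\ge0$, every solution of \eqref{SEuler} on $\T^2$ with $\norm{\omega_0}_{L^\infty}\le M$ satisfies
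\[
\E\norm{u(t)}^2\le C_{R,\varepsilon,M}(1+t)^{-1/(\alpha-1)}.
\]
\end{Theorem}

\begin{proof}
The form $\LL N_1$ is invariant under translations. Evaluating \eqref{X} on Fourier modes gives $\LL N_1(f)=-2\pi^2\sum_{k\ne0}d(k)|\widehat f(k)|^2$, where
\[
d(k)\triangleq\sum_{j\ne-k}F(j/R)(j\times k)^2\Big(\frac1{|k|^2}-\frac1{|k+j|^2}\Big).
\]
Let $d_\infty(k)$ be the corresponding integral over $j\in\R^2$. For $a,b>0$, the average of $\sin^2\phi/(a^2+b^2+2ab\cos\phi)$ over the circle is $1/(2\max\{a,b\}^2)$. Hence
\[
d_\infty(k)=\frac12\int_{\R^2}F(\xi/R)\big(|\xi|^2-|k|^2\big)_+\d\xi\ge cR^4\IP{k/R}^{-2\alpha}.
\]

We compare $d$ with $d_\infty$. For the part containing $|k|^{-2}$, the sum equals the integral by Poisson summation, because the Fourier transform of the summand is supported in $\{|x|\le1/R\}$.

In the other part, substitute $\xi=j+k$. Let $g$ be the function with $\widehat g(\xi)=F((\xi-k)/R)$. It is supported in $\{|x|\le1/4\}$. The sum and the integral are the values at $0$ of $(k^\perp\cdot\nabla)^2\Delta^{-1}g$, computed on $\T^2$ and on $\R^2$ respectively. The difference of the two fundamental solutions of $\Delta$ is smooth in $\{|x|<1\}$. On the support of $g$ it agrees with a fixed function $H\in C_c^\infty(\R^2)$. By Parseval's identity and Peetre's inequality,
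\[
|d(k)-d_\infty(k)|\lesssim|k|^2\int_{\R^2}F\Big(\frac{\xi-k}R\Big)|\xi|^2|\widehat H(\xi)|\d\xi\lesssim|k|^2\IP{k/R}^{-2\alpha-4}\le R^2\IP{k/R}^{-2\alpha-2}.
\]
For large $R$ it follows that $d(k)\ge\frac12d_\infty(k)\ge c|k|^{-2\alpha}$ for all $k\ne0$.

It\^o's formula in the Gelfand triple $L^2\subset H^{-1}\subset H^{-2}$ now gives $y'\le-c\varepsilon^2\E\norm{\omega}_{-\alpha}^2$ for $y=\E\norm{u}^2$. By interpolation, $\norm{\omega}_{-1}^{2\alpha}\le\norm{\omega}_{-\alpha}^2\norm{\omega}^{2\alpha-2}$. Jensen's inequality yields $y'\le-c\varepsilon^2M^{2-2\alpha}y^\alpha$, which proves the theorem.
\end{proof}

\subsection{Open Problems}

Two questions are not answered here. First, we do not know whether the decay is exponential when $\varepsilon^2$ is small compared with $\norm{\omega_0}_{L^\infty}$. Our argument waits for rare bursts of the noise and gives only an algebraic rate. Second, we do not treat general anisotropic noise, or noise of finite rank on $\T^2$. In those cases \eqref{KTW} need not have a sign for $s=-1$, and a different Lyapunov function seems necessary.

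\appendix
\section{Auxiliary Results}\label{S:appendix}

\subsection{Estimates for the Nonlinear Term}

Let $\phi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $S_j\triangleq\sum_l\phi(2^{-j}l)\Pi_l$ for $j\ge0$, $S_{-1}\triangleq0$, and $f_j\triangleq(S_j-S_{j-1})f$. Smooth dyadic multipliers are uniformly bounded on $L^\infty(\Sp)$, and polynomials satisfy Bernstein's inequality \cite{DX}. Hence, for $f$ with zero mean and $r\in\R$,
\begin{equation}\label{Bernstein}
\norm{\Lambda^rf_j}_{L^\infty}+2^{-j}\norm{\nabla\Lambda^rf_j}_{L^\infty}\le C_r2^{rj}\norm{f}_{L^\infty}.
\end{equation}
The three Cartesian components of $\nabla^\perp$ generate rotations, so they commute with every $\Pi_l$. We apply multipliers to $u$ componentwise. We also use the identity
\begin{equation}\label{stress}
\int_{\Sp}\Delta\psi\;v\cdot\nabla\psi\d x=-\int_{\Sp}(\nabla_{\nabla\psi}v)\cdot\nabla\psi\d x\qquad\text{if }{\rm div}\,v=0,
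\end{equation}
which follows from one integration by parts.

\begin{Lemma}\label{Lem-nonlinear}
Estimates \eqref{NL1} and \eqref{NL2} hold for all $\omega,\theta\in L^\infty(\Sp)$ with zero mean, where $u=\nabla^\perp\Delta^{-1}\omega$.
\end{Lemma}

\begin{proof}
The first estimate uses Bony's decomposition \cite{BCD}. The second uses harmonic extension, in the manner of \cite{LS}. Let $\psi\triangleq\Delta^{-1}\omega$.

\textit{\underline{Proof of \eqref{NL1}}.} For smooth $\chi$ we have $\IP{u\cdot\nabla\omega,\chi}=\int\Delta\psi\,\nabla^\perp\chi\cdot\nabla\psi\d x$. By \eqref{stress} and $\nabla\psi=u\times x$, this is a finite sum of terms $\IP{vw,B\chi}$. Here $v,w$ are Cartesian components of $u$, and $B$ is a second-order differential operator with smooth coefficients. Since $B$ maps $H^{3/2}$ to $H^{-1/2}$, it suffices to bound $vw$ in $H^{1/2}$.

Write $vw=\sum_{j\ge0}G_j$, where $G_j\triangleq v_jS_jw+w_jS_{j-1}v$. This is a polynomial of degree at most $2^{j+2}$. By \eqref{Bernstein},
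\[
\norm{G_j}\lesssim2^{-j}\norm{\omega}_{L^\infty}\norm{S_ju}.
\]
The $k$-th dyadic block of $vw$ receives contributions only from $j\ge k-3$. Young's inequality for sequences therefore gives
\[
\norm{vw}_{H^{1/2}}^2\lesssim\sum_j2^j\norm{G_j}^2\lesssim\norm{\omega}_{L^\infty}^2\sum_j2^{-j}\norm{S_ju}^2\lesssim\norm{\omega}_{L^\infty}^2\sum_{l\ge1}l^{-1}\norm{\Pi_lu}^2 .
\]
Since $\norm{\Pi_lu}^2=\lambda_l^{-1}\norm{\Pi_l\omega}^2$, the last sum is at most $C\norm{\omega}_{-3/2}^2$.

\textit{\underline{Proof of \eqref{NL2}}.} On the cylinder $\mathcal C\triangleq\Sp\times(0,\infty)$, with gradient $\overline\nabla$, set
\[
\Xi\triangleq e^{-\tau\Lambda}\Lambda^{-1}\theta,\qquad U\triangleq\nabla^\perp e^{-\tau\Lambda}\psi .
\]
The function $\Xi$ is harmonic. The field $U$ is divergence-free and tangent to each sphere. Green's formula on $\{\tau>\tau_0\}$, followed by $\tau_0\downarrow0$, gives
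\[
-\IP{u\cdot\nabla\theta,\Lambda^{-1}\theta}=\IP{\theta,u\cdot\nabla\Lambda^{-1}\theta}=\int_{\mathcal C}\overline\nabla\Xi\cdot\overline\nabla(U\cdot\overline\nabla\Xi)=\int_{\mathcal C}(\overline\nabla_{\overline\nabla\Xi}U)\cdot\overline\nabla\Xi .
\]
The last integral is bounded by $\norm{\overline\nabla U}_{L^2(\mathcal C)}\norm{\overline\nabla\Xi}_{L^4(\mathcal C)}^2$. For the first factor,
\[
\norm{\overline\nabla U}_{L^2(\mathcal C)}^2\lesssim\int_0^\infty\norm{e^{-\tau\Lambda}\omega}^2\d\tau=\tfrac12\norm{\omega}_{-1/2}^2 .
\]
For the second, \eqref{Bernstein} and the contractivity of $e^{-\tau\Lambda}$ on $L^\infty$ give $\norm{\overline\nabla\Xi_j(\tau)}_{L^\infty}\lesssim\norm{\theta}_{L^\infty}$. Also $\norm{\overline\nabla\Xi_j(\tau)}\lesssim e^{-2^{j-1}\tau}\norm{\theta_j}$. With $m_j\triangleq(\norm{\theta}_{L^\infty}\norm{\theta_j})^{1/2}$, we obtain
\[
\norm{\overline\nabla\Xi(\tau)}_{L^4}^4\lesssim\Big(\sum_je^{-2^{j-2}\tau}m_j\Big)^4\lesssim\sum_je^{-2^{j-2}\tau}(2^j\tau)^{-1/2}m_j^4 .
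\]
The second step is H\"older's inequality, together with $\sup_{\tau>0}\sum_je^{-2^{j-2}\tau}(2^j\tau)^{1/6}<\infty$. Integration in $\tau$ gives
\[
\norm{\overline\nabla\Xi}_{L^4(\mathcal C)}^4\lesssim\sum_j2^{-j}m_j^4\lesssim\norm{\theta}_{L^\infty}^2\norm{\theta}_{-1/2}^2 .\qedhere
\]
\end{proof}

\subsection{It\^o's Formula and Well-posedness}

As before, we take $\varepsilon=1$. The next proof follows the renormalization procedure of \cite{KTW}: we regularize, and use the uniformity of the cancellation estimate to pass to the limit.

\begin{Lemma}\label{Lem-Ito}
Let $\theta$ be an adapted process with zero mean, weakly continuous in $L^2$ and bounded there by a deterministic constant. Suppose that
\[
{\rm d}\theta=\Big(g+\frac12\sum_i\Q_i^2\theta\Big)\d t+\sum_i\Q_i\theta\d W_i,
\]
where $g$ is progressively measurable with paths in $L^1_{\rm loc}([0,\infty);H^{-1})$. If $A$ is a symmetric pseudo-differential operator of order at most $-1$, then
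\begin{equation}\label{Ito}
{\rm d}\q_A(\theta)=\big(\LL\q_A(\theta)+2\IP{A\theta,g}\big)\d t+\sum_iX_i\q_A(\theta)\d W_i .
\end{equation}
Moreover, every tracer, and in particular every solution, satisfies almost surely
\begin{equation}\label{enstrophy}
\norm{\theta(t)}^2+2\nu\int_0^t\norm{\nabla\theta}^2\d t'=\norm{\theta_0}^2,\qquad t\ge0,
\end{equation}
where the integral term is absent if $\nu=0$.
\end{Lemma}

\begin{proof}
If $A$ is smoothing, \eqref{Ito} is the usual It\^o formula in $H^{-2}$, combined with \eqref{X}. In general, we apply it to $A_\tau\triangleq e^{\tau\Delta/2}Ae^{\tau\Delta/2}$. As $\tau\downarrow0$, the forms $X_i\q_{A_\tau}$ and $\LL\q_{A_\tau}$ converge to those of $A$ on smooth functions. By the uniform bound of Lemma \ref{Lem-cancel}, they converge on all of $L^2$. Also $A_\tau\theta\to A\theta$ boundedly in $H^1$. Dominated convergence gives \eqref{Ito}.

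For \eqref{enstrophy} we repeat the argument with $A$ equal to the identity. The noise terms tend to zero, since all commutators vanish in the limit, and the viscous term converges. To treat the transport term, let
\[
\Phi(r)\triangleq\IP{u\cdot\nabla e^{r\Delta}\theta,\,e^{(\tau-r)\Delta}\theta},\qquad 0\le r\le\tau .
\]
Then $\Phi(\tau)=-\Phi(0)$, and the polarized form of \eqref{stress} bounds $\Phi'$. This gives
\[
|\IP{u\cdot\nabla\theta,e^{\tau\Delta}\theta}|\le\norm{\nabla u}_{L^3}\int_0^\tau\norm{\nabla e^{r\Delta}\theta}_{L^3}\norm{\nabla e^{(\tau-r)\Delta}\theta}_{L^3}\d r .
\]
The quantity $r^{1/2}\norm{\nabla e^{r\Delta}\theta}_{L^3}$ is bounded by $C\norm{\theta}_{L^3}$ and tends to $0$ as $r\downarrow0$. So the right side tends to zero boundedly. This is the commutator lemma of DiPerna and Lions \cite{DL}.
\end{proof}

For completeness we adapt the standard well-posedness argument \cite{Yudovich,BFM} to the sphere.

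\begin{Proposition}\label{Prop-wp}
For every $\nu\ge0$ and every bounded $\omega_0$ with zero mean, \eqref{SEuler} has a unique solution. On each ball of $L^\infty$, the map $\omega_0\mapsto\omega(t)$ is continuous from $H^{-1}$ to $L^2(\Omega;H^{-1})$.
\end{Proposition}

\begin{proof}
For $\nu>0$, the equation is coercive in the triple $H^1\subset L^2\subset H^{-1}$, since the transport terms do not contribute to the $L^2$ balance. The variational theory \cite{AV} gives a global solution. Let $\Psi$ be convex with bounded second derivative. It\^o's formula \cite{Krylov} gives
\[
{\rm d}\int\Psi(\omega)\d x=-\nu\int\Psi''(\omega)|\nabla\omega|^2\d x\d t,
\]
and the $L^\infty$ bound follows.

Let $\omega,\omega'$ be solutions bounded by $M$, with viscosities $\nu,\nu'\ge0$. Put $w\triangleq u-u'$ and $\eta\triangleq\E\norm{w}^2$. We apply \eqref{Ito} to $N_1(\omega-\omega')$. The noise contributes a nonpositive drift, by \eqref{shell}. By \eqref{stress}, the nonlinearity contributes at most $2\int|\nabla u||w|^2\d x$. We have $\norm{w}_{L^\infty}\lesssim M$ and $\norm{\nabla u}_{L^r}\lesssim rM$ for $r\ge2$. Hence
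\[
\eta'\le C_M\big(r\eta^{1-1/r}+|\nu-\nu'|\big),\qquad r\ge2 .
\]
Optimizing in $r$ and applying Osgood's lemma yields uniqueness and continuity. It also shows that the viscous solutions converge in $L^2(\Omega;H^{-1})$ as $\nu\downarrow0$, locally uniformly in time. This convergence and the $L^\infty$ bound allow us to pass to the limit in \eqref{Ito-form}, tested against smooth functions. The limit has a modification that is continuous in $H^{-2}$, and it is a solution for $\nu=0$.
\end{proof}

The continuity statement is an instance of the restricted Feller property under mismatched metrics of \cite{KTW}: bounds are measured in $L^\infty$ and continuity in $H^{-1}$. The invariant measures in Corollary \ref{Cor-main} are understood as Borel measures for the $H^{-1}$ topology.

\begin{thebibliography}{99}

\bibitem{AV} A. Agresti and M. Veraar, The critical variational setting for stochastic evolution equations, \emph{Probab. Theory Related Fields} 188 (2024).

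\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BFZ} R. Bai, C. Feng and H. Zhao, Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise, arXiv:2606.29352.

\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{BFM} Z. Brze\'zniak, F. Flandoli and M. Maurelli, Existence and uniqueness for stochastic 2D Euler flows with bounded vorticity, \emph{Arch. Ration. Mech. Anal.} 221 (2016).

\bibitem{CM} M. Coghi and M. Maurelli, Existence and uniqueness by Kraichnan noise for 2D Euler equations with unbounded vorticity, arXiv:2308.03216.

\bibitem{CDG} M. Coti Zelati, T. D. Drivas and R. S. Gvalani, Mixing by statistically self-similar Gaussian random fields, \emph{J. Stat. Phys.} 191 (2024).

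\bibitem{CFH} D. Crisan, F. Flandoli and D. D. Holm, Solution properties of a 3D stochastic Euler fluid equation, \emph{J. Nonlinear Sci.} 29 (2019).

\bibitem{DX} F. Dai and Y. Xu, \emph{Approximation Theory and Harmonic Analysis on Spheres and Balls}, Springer, 2013.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem{DKK} D. Dolgopyat, V. Kaloshin and L. Koralov, Sample path properties of the stochastic flows, \emph{Ann. Probab.} 32 (2004).

\bibitem{DE} T. D. Drivas and T. M. Elgindi, Singularity formation in the incompressible Euler equation in finite and infinite time, \emph{EMS Surv. Math. Sci.} 10 (2023).

\bibitem{FGL1} F. Flandoli, L. Galeati and D. Luo, Scaling limit of stochastic 2D Euler equations with transport noises to the deterministic Navier--Stokes equations, \emph{J. Evol. Equ.} 21 (2021).

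\bibitem{FGL2} F. Flandoli, L. Galeati and D. Luo, Quantitative convergence rates for scaling limit of SPDEs with transport noise, \emph{J. Differential Equations} 394 (2024).

\bibitem{GGM} L. Galeati, F. Grotto and M. Maurelli, Anomalous regularization in Kraichnan's passive scalar model, arXiv:2407.16668.

\bibitem{GY} B. Gess and I. Yaroslavtsev, Stabilization by transport noise and enhanced dissipation in the Kraichnan model, arXiv:2104.03949.

\bibitem{Holm} D. D. Holm, Variational principles for stochastic fluid dynamics, \emph{Proc. R. Soc. A} 471 (2015).

\bibitem{IJ} A. D. Ionescu and H. Jia, Non-linear inviscid damping near monotonic shear flows, \emph{Acta Math.} 230 (2023).

\bibitem{KTW} K. H. Karlsen, H. Tang and F.-Y. Wang, Stochastic Euler equations with pseudo-differential noise: continuous and discontinuous perturbations in compressible and incompressible flows, arXiv:2605.16963.

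\bibitem{Kraichnan} R. H. Kraichnan, Eddy viscosity in two and three dimensions, \emph{J. Atmos. Sci.} 33 (1976).

\bibitem{Krylov} N. V. Krylov, A relatively short proof of It\^o's formula for SPDEs and its applications, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem{LS} E. Lenzmann and A. Schikorra, Sharp commutator estimates via harmonic extensions, \emph{Nonlinear Anal.} 193 (2020).

\bibitem{Luo} D. Luo, Enhanced dissipation for stochastic Navier--Stokes equations with transport noise, arXiv:2111.12931.

\bibitem{LT} D. Luo and B. Tang, Anomalous regularity and scaling limit by rough transport noise for stochastic 2D fluid models on the torus, arXiv:2611.12003.

\bibitem{LTZ} D. Luo, B. Tang and G. Zhao, An elementary approach to mixing and dissipation enhancement by transport noise, arXiv:2402.07484.

\bibitem{Raimond} O. Raimond, Flots browniens isotropes sur la sph\`ere, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).

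\bibitem{Tang} H. Tang, On the stochastic Euler--Poincar\'e equations driven by pseudo-differential/multiplicative noise, \emph{J. Funct. Anal.} 285 (2023).

\bibitem{Taylor} M. E. Taylor, \emph{Pseudodifferential Operators}, Princeton University Press, 1981.

\bibitem{Wang} F.-Y. Wang, \emph{Harnack Inequalities for Stochastic Partial Differential Equations}, Springer, 2013.

\bibitem{Yudovich} V. I. Yudovich, Non-stationary flows of an ideal incompressible fluid, \emph{Zh. Vychisl. Mat. Mat. Fiz.} 3 (1963).

\end{thebibliography}

\end{document}
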